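\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\ii}{\mathbf i}
\newcommand{\curv}{\mathit{curv}}
\newcommand{\mincurv}{\mathit{min.curv}^\perp}
\newcommand{\bend}{\mathit{bend}}
\newcommand{\head}[1]{\par\medskip\textbf{#1}}
\newcommand{\pf}{\par\smallskip\textit{Proof.} }
\newcommand{\QED}{\hfill$\square$\par}

\title{Curvature, Expansion, Gaussian Fields\\ and Immersions in Linear Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct \emph{expanding maps} from $\R^m$ to the unit ball of dimension $m+k$ whose curvatures are \emph{bounded in terms of $m/k$ alone}. It follows that the least curvature of such maps, and of immersed $m$-tori, stays bounded if and only if $k\geq const\cdot m$. The earlier constructions needed $k$ of order $m^2$.

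We also show that every closed $m$-manifold immerses into the unit $2m$-ball with curvature bounded by a universal constant, and that curvature $\sqrt3+\varepsilon$ is reached in dimension $O_\varepsilon(m)$.
\end{abstract}

\tableofcontents

\section{Introduction}

\textbf{The normal curvature} $\curv^\perp(f)$ of a smooth immersion $f:X\to\R^N$ is the supremum of $|\mathrm{II}(v,v)|$ over the tangent vectors $v$ of unit length in the induced metric. Its infimum over all immersions of $X$ into the closed unit ball $B^N=B^N(1)$ is denoted $\mincurv(X,B^N)$.

\head{Expanding Maps and $\D(m,N)$.} A smooth map $f:\R^m\to\R^N$ is \emph{expanding} if $|df(v)|\geq|v|$ for all $v$. Its \emph{relative curvature} $\curv(f)\geq\curv^\perp(f)$ is the supremum of the curvatures of the images of straight lines. Following Gromov [Gr2022], we write $\D(m,N)$ for the infimum of $\curv(f)$ over the expanding maps $\R^m\to B^N$.

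\head{Gromov's Bounds.} The main theorem (1.1.A) of [Gr2022] says that\footnote{The letters $C$ and $c$ stand for positive universal constants, which may change from line to line. They never depend on any dimension.}
\[
\D(m,N)\leq\sqrt{\frac{3m}{m+2}}+C\frac m{\sqrt N}\quad(N\geq2m),\qquad
\D(m,m+k)\leq6\frac{m^{3/2}}k\quad(k<m),
\]
and that $\D(m,N)=\sqrt{3m/(m+2)}$ for $N\geq100m^2$. The lower bound in this equality comes from the work of Petrunin [Pet2024], who proved that $\mincurv(\T^m,B^N)\geq\sqrt{3m/(m+2)}$ for all $N$.

These estimates give bounded curvature only for $N\geq cm^2$. For $N$ proportional to $m$ they give the order $\sqrt m$, which is the curvature of the Clifford torus in $B^{2m}$.

\head{The Equivariant Barrier.} For $N\geq2m$, Gromov's maps are isometric immersions of the form $x\mapsto(r_je^{\ii\langle\xi_j,x\rangle})_{j\leq N/2}$ with $\sum r_j^2\leq1$. In this class the order $m/\sqrt N$ cannot be improved. Indeed, the curvature $\kappa$ of such a map is at least $r_j|\xi_j|^2$ for each $j$, so that
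\[
m=\sum r_j^2|\xi_j|^2\leq\kappa\sum r_j\leq\kappa\sqrt{N/2}.
\]
We shall see that maps without symmetry do much better.

\subsection{Immersions with Bounded Curvature and New Bounds on $\D(m,N)$}

\textbf{1.1.A. Linear Codimension Theorem.} {\it There are universal constants $C$, $\gamma\geq1$ and $\alpha>0$ with the following properties.

$\bullet_{\geq2m}$ For $N\geq2m$,
\[
\D(m,N)\leq\sqrt{\frac{3m}{m+2}}+C\sqrt{\frac mN\log\frac Nm}.
\]

$\bullet_{\leq2m}$ For $1\leq k\leq m$,
\[
\D(m,m+k)\leq C\min\left\{\Big(\frac mk\Big)^\gamma,\ \frac{m^{3/2}}{k^{1+\alpha}}\right\}.
\]}

In the range $2m\leq N\leq100m^2$ this divides Gromov's error term by at least $c\sqrt{m/\log m}$ (for $m\geq2$). In the range $k\leq m$ it gains a power of $k$ throughout, and it replaces $\sqrt m$ by a constant when $k$ is proportional to $m$.

\smallskip
\textit{About the Proof.} The case of large $N/m$ is treated in section 3, the bound $(m/k)^\gamma$ in 4.1, and the bound $m^{3/2}/k^{1+\alpha}$ in 4.2. Together with a known lower bound, recalled in 5.1, these constructions locate the threshold for bounded curvature.

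\head{1.1.B. Threshold Corollary.} {\it For a sequence of codimensions $k=k(m)\geq1$ the following are equivalent:

{\rm(i)} $\sup_m\D(m,m+k)<\infty$;

{\rm(ii)} $\sup_m\mincurv(\T^m,B^{m+k})<\infty$;

{\rm(iii)} $\inf_mk/m>0$.}

\medskip
All our upper bounds rest on the next statement. Here $\|d^if\|$ is the supremum of $|\partial_v^if(x)|$ over all points $x$ and all unit vectors $v$.\footnote{By Banach's theorem on symmetric multilinear maps of Euclidean spaces, the same number bounds $|d^if(v_1,\dots,v_i)|$ for all unit vectors $v_1,\dots,v_i$.}

\head{1.1.C. Almost Isometric $\sqrt3$-Theorem.} {\it If $0<\varepsilon\leq\frac12$ and $N\geq Cm\,\varepsilon^{-2}\log(1/\varepsilon)$, then there is a smooth map $f:\R^m\to B^N$ such that
\[
|v|\leq|df(v)|\leq(1+\varepsilon)|v|,\qquad\|d^2f\|\leq\sqrt3+\varepsilon,\qquad\|d^3f\|\leq C.
\]}

\head{1.1.D. $\delta$-Approximation in Linear Dimension.} {\it Let $X$ be a closed $m$-manifold, $0<\varepsilon\leq\frac12$ and $N\geq Cm\,\varepsilon^{-2}\log(1/\varepsilon)$. For every $\delta>0$, every continuous map $g:X\to\R^N$ lies within uniform distance $\delta$ of an immersion with $\curv^\perp\leq(\sqrt3+\varepsilon)/\delta$. In particular,
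\[
\mincurv(X,B^N)\leq\sqrt3+\varepsilon.
\]}

By Petrunin's inequality, $\sqrt3$ cannot be replaced by a smaller constant.

\pf We use the stretching argument of [Gr2022, 1.1.B]. Take a Whitney immersion $\psi:X\to\R^{2m}$ and the map $f$ from 1.1.C for $2m$ and $\varepsilon/2$. Take $\delta'<\delta$ close to $\delta$, and a smooth $g_1$ within $\delta-\delta'$ of $g$. Along the unit speed geodesics of the $\psi$-induced metric, the map $g_1+\delta'f(\lambda\psi)$ has speed at least $\delta'\lambda-O(1)$ and acceleration at most $\delta'\lambda^2(\sqrt3+\varepsilon/2)+O(\lambda)$. It remains to take $\lambda$ large. \QED

\medskip
If one only asks for a universal bound on the curvature, then nothing has to be added to Whitney's dimension.

\head{1.1.E. Whitney Theorem with Bounded Curvature.} (See 4.3.) {\it Let $X$ be a closed $m$-manifold and let $k$ be an integer with $1\leq k\leq N-\frac32m$. Then every immersion $X\to\R^N$ is regularly homotopic to an immersion $f:X\to B^N$ with
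\[
\curv^\perp(f)\leq C(N/k)^\gamma.
\]
In particular, all closed $m$-manifolds satisfy $\mincurv(X,B^{2m})\leq C$, and for $m\geq4$ the same holds in $B^{2m-1}$.}

\head{1.1.F. Remarks.} (a) These results answer the following questions from [Gr2022].

$\bullet$ The equality $\D(m,2m)=\sqrt m$ (section 1.1 there) fails for large $m$.

$\bullet$ For large $m$, the Clifford torus does not minimize curvature among the immersions $\T^m\to B^{2m}$. This is the Clifford Tori Extremality Problem, raised again in [Gr2025, section 2].

$\bullet$ The bound $const\cdot\sqrt m$ for all closed $m$-manifolds in $B^{2m}$ (section 4.4 there) is true, even without the factor $\sqrt m$.

$\bullet$ The ratio $\mincurv((S^2)^l,B^{10l})/\sqrt l$ (section 1 there) does tend to zero.

(b) We do \emph{not} determine the order of $\D(m,m+k)$ when $k/m\to0$. Our exponent $\gamma$ is large, and for bounded $k$ we do not improve on the order $m^{3/2}$. See 5.2.

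\subsection{Equidimensional Maps of Bands}

\textbf{Tame Maps.} Call a smooth map $F$ between Euclidean domains \emph{$\Lambda$-tame} if
\[
\Lambda^{-1}|v|\leq|dF(v)|\leq\Lambda|v|\quad\mbox{and}\quad\|d^2F\|\leq\Lambda.
\]
For an immersion $f$ of a Euclidean space, put
\[
\bend(f)=\sup_{x,\,v\neq0}\frac{|\partial_v^2f(x)|}{|\partial_vf(x)|^2}\geq\curv(f).
\]
Two facts will be used repeatedly. First, a $\Lambda$-tame $F$ takes a curve with speed $1$ and acceleration $\leq\kappa$ at a point to a curve with speed $\geq\Lambda^{-1}$ and acceleration $\leq\Lambda(1+\kappa)$. Hence
\begin{equation}\label{comp}
\curv^\perp(F\circ f)\leq\Lambda^3(1+\curv^\perp(f)),\qquad\bend(F\circ f)\leq\Lambda^3(1+\bend(f)).
\end{equation}
Second, call $f:\R^m\to\R^N$ a \emph{uniform immersion} if $\inf_{x,|v|=1}|\partial_vf(x)|>0$. Rescaling the source and the target shows that
\begin{equation}\label{scale}
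\D(m,N)\leq R\cdot\bend(f)\quad\mbox{for every uniform immersion }f:\R^m\to B^N(R).
\end{equation}

\head{1.2.A. Wide Band Theorem.} (See 4.1.) {\it For all $m,k\geq1$ there is a $\Lambda$-tame map
\[
\Phi:\R^m\times B^k\to B^{m+k}\quad\mbox{with}\quad\Lambda^3\leq C\Big(1+\frac mk\Big)^\gamma.
\]
In particular, $z\mapsto\Phi(\Lambda z)$ is an equidimensional expanding map from the band $\R^m\times B^k(1/\Lambda)$ to the unit ball.}

\smallskip
For $k=m$ the radius of this band is a universal constant, while [Gr2022, 4.2.D] gives a radius of order $m^{-1/2}$.

\subsection{Earlier Work, Sources of the Ideas and the Plan}

The closest earlier work is [Gr2022], together with the lectures [Gr2025]. Later papers, such as [Pet2024], [CL2026], [Raf2026] and [Ya2026], study lower bounds and extremal immersions in large dimensions. We know of no earlier improvement of the order of Gromov's two upper bounds.

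Our starting point is the Gaussian kernel embedding of Euclidean space into the unit sphere of a Hilbert space. It has curvature $\sqrt3$ and is a relative of the limit Veronese map of [Gr2022, 6.1]. We project it at random to $\R^N$. Random projections of manifolds are well studied, e.g.\ in [BW2009], but the dimension they need grows with the volume, and here the volume is infinite. The projection is therefore bound to fail somewhere. In section 2 we estimate the probability that it fails at many separated points.

In section 3 we add one variable and restrict the random map of $\R^{m+1}$ to a graph over $\R^m$ which avoids all the failures. The count of binary trees used there is the renormalization scheme of Sznitman [Sz2012] and R\'ath [Rat2015]. Graphs that avoid a sparse random set are the subject of Lipschitz percolation [DDGHS2010], [GS2017]. We need a smooth version with derivative bounds independent of the dimension, and we prove it from scratch.

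Section 4 deals with small codimensions. Repeated rolling, the torus-by-torus construction and the unfolding of folds all come from section 4 of [Gr2022]. We replace the circles in the first by the maps from 1.1.C, start the second from a better map, and adapt the third to Whitney umbrellas. The truncation in 4.2 uses restricted isometries [CT2005] and is close in spirit to the Kashin representations of [LV2010].

Section 5 recalls the lower bound and lists what remains open.

\section{Gaussian Fields and Deviations of Their Jets}

\textbf{Three Gaussian Inequalities.} We use the following standard results (see [Ve2018], sections 5.2, 7.2 and Theorem 9.1.1). Below, $g$ is a standard Gaussian vector in a Euclidean space $V$.

(G1) \textit{Concentration.} If $S:V\to\R$ is $L$-Lipschitz, then $\Prob\{S(g)>\E S(g)+t\}\leq e^{-t^2/2L^2}$ for $t>0$.

(G2) \textit{Sudakov--Fernique inequality.} If centered Gaussian processes satisfy $\E(Y_s-Y_t)^2\leq\E(Y'_s-Y'_t)^2$ for all $s,t$, then $\E\sup Y_t\leq\E\sup Y'_t$.

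(G3) \textit{Matrix deviation inequality.} If $M:V\to\R^N$ is a matrix with independent standard Gaussian entries and $T$ is a subset of the unit sphere of $V$, then
\[
\E\sup_{u\in T}\Big|\frac{|Mu|}{\sqrt N}-1\Big|\leq\frac C{\sqrt N}\,\E\sup_{u\in T}|\langle g,u\rangle|.
\]

\head{2.A. The Hilbert Space Model.} Let $\xi$ be a standard Gaussian vector in $\R^n$. Let $H$ be the space of complex square integrable functions of $\xi$, regarded as a real Hilbert space. Define
\[
\varphi:\R^n\to H,\qquad\varphi(y)=e^{\ii\langle y,\xi\rangle},\qquad\mbox{so that}\quad\langle\varphi(y),\varphi(y')\rangle=e^{-|y-y'|^2/2}.
\]
For a unit vector $v$, the derivative $\partial_v^i\varphi(y)=(\ii\langle v,\xi\rangle)^i\varphi(y)$ has norm $\mu_i$, where
\[
\mu_0=\mu_1=1,\qquad\mu_2=\sqrt3,\qquad\mu_3=\sqrt{15}.
\]
Collect the normalized derivatives near a point $z$ in the set of unit vectors
\[
T(z)=\{\mu_i^{-1}\partial_v^i\varphi(y):\ |y-z|\leq1,\ |v|=1,\ 0\leq i\leq3\}.
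\]
Let $W$ be the isonormal process on $H$, that is, the centered Gaussian process with covariance $\langle u,u'\rangle$. We claim that
\begin{equation}\label{width}
\E\sup_{u\in T(z)}|W(u)|\leq C\sqrt n,
\end{equation}
\begin{equation}\label{decay}
|\langle u,u'\rangle|\leq Ce^{-|z-z'|}\quad\mbox{for }u\in T(z),\ u'\in T(z').
\end{equation}

The moments of $\langle w,\xi\rangle$ depend only on $|w|$. So H\"older's inequality gives, for unit $v,v'$ and $i\leq3$,
\[
\|\partial_v^i\varphi(y)-\partial_{v'}^i\varphi(y')\|\leq C(|y-y'|+|v-v'|).
\]
Thus $T(z)$ is a union of four $C$-Lipschitz images of a subset of a ball of radius $2$ in $\R^{2n}$. On each of these, $\E\sup W\leq C\sqrt n$ by (G2), and $\E\sup|W|\leq1+2\E\sup W$ by symmetry. This proves (\ref{width}).

Up to a factor of absolute value $\leq1$, the product $\langle u,u'\rangle$ is a derivative of order $\leq6$ of $e^{-|w|^2/2}$ along unit vectors, taken at a point with $|w|\geq|z-z'|-2$. It is therefore bounded by $C(1+|w|)^6e^{-|w|^2/2}\leq Ce^{-|w|}$. This proves (\ref{decay}).

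\head{2.B. The Random Map.} Take independent copies $W_1,\dots,W_N$ of $W$ and put
\[
G:\R^n\to\R^N,\qquad G(y)=N^{-1/2}\big(W_1(\varphi(y)),\dots,W_N(\varphi(y))\big).
\]
The coordinates of $\sqrt NG$ are independent Bargmann--Fock fields. Each is distributed as the series $e^{-|y|^2/2}\sum_Ig_Iy^I/\sqrt{I!}$ over multi-indices $I$, with independent standard Gaussian $g_I$. So we may take $G$ to be smooth, and its derivatives are obtained by replacing $\varphi$ with the derivatives of $\varphi$. The \emph{deviation} of $G$ near $z$ is
\[
Z(z)=\max\Big\{\big|\mu_i^{-1}|\partial_v^iG(y)|-1\big|:\ |y-z|\leq1,\ |v|=1,\ 0\leq i\leq3\Big\}.
\]

\head{2.C. Simultaneous Deviation Lemma.} {\it Let $z_1,\dots,z_q\in\R^n$ satisfy
\begin{equation}\label{sep}
\sum_{b=1}^qe^{-|z_a-z_b|}\leq2\quad\mbox{for every }a.
\end{equation}
If $\eta>0$ and $\eta^2N\geq Cn$, then
\[
\Prob\{Z(z_a)>\eta\mbox{ for all }a\}\leq e^{-c\eta^2Nq}.
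\]}

\pf Take finite sets $T_a\subset T(z_a)$ and let $V\subset H$ be their span. On $V$, the processes $W_1,\dots,W_N$ are the rows of a standard Gaussian matrix $M$. Put
\[
S(M)=\sum_{a=1}^q\max_{u\in T_a}\Big|\frac{|Mu|}{\sqrt N}-1\Big|.
\]
By (G3) and (\ref{width}), $\E S\leq Cq\sqrt{n/N}\leq q\eta/2$.

Choose any $u_a\in T_a$. By (\ref{decay}) and (\ref{sep}), the absolute row sums of their Gram matrix are at most $C$, and hence so is its operator norm. Therefore every linear map $\Delta:V\to\R^N$ satisfies
\[
\sum_a|\Delta u_a|\leq\sqrt q\,\Big(\sum_a|\Delta u_a|^2\Big)^{1/2}\leq C\sqrt q\,\|\Delta\|_{HS}.
\]
It follows that $S$ is $C\sqrt{q/N}$-Lipschitz for the Hilbert--Schmidt norm, and (G1) gives $\Prob\{S>q\eta\}\leq e^{-c\eta^2Nq}$. Now let the $T_a$ increase so that their parameters $(y,v,i)$ exhaust countable dense sets. Then $S$ increases to $\sum_aZ(z_a)$, and the lemma follows. \QED

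\section{Graphs Avoiding Bad Points and the $\D(m,N)$-Bound for Large $N/m$}

In this section $n=m+1$, and $G:\R^m\times\R\to\R^N$ is the random map from 2.B.

\head{3.A. Good Graph Lemma.} {\it Let $0<\eta\leq\frac12$ and $N\geq Cn\,\eta^{-2}\log(1/\eta)$. For every $R>0$ there are a realization of $G$ and a smooth function $\tau:\R^m\to\R$ such that $\|d^i\tau\|\leq\eta$ for $i=1,2,3$, and
\begin{equation}\label{good}
(1-\eta)\mu_i\leq|\partial_v^iG(x,\tau(x))|\leq(1+\eta)\mu_i
\end{equation}
for all $|x|\leq R$, all unit $v\in\R^n$ and $0\leq i\leq3$.}

\smallskip
The point is that $N$ does not depend on $R$. The proof takes four steps.

\head{Step 1. \textit{Scales and Bad Points.}} Let $K=C_1/\eta$, where the universal constant $C_1\geq1000$ is fixed in step 3. Put
\[
r_0=1,\qquad r_{j+1}=2^jKr_j,
\]
and choose $J\geq1$ with $r_J\geq2R$. For each $j$ fix a maximal $r_j$-separated set $\mathcal N_j\subset\R^n$. Every point of $\R^n$ is within $r_j$ of $\mathcal N_j$, and a ball of radius $t$ contains at most $(2t/r_j+1)^n$ points of $\mathcal N_j$.

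$\bullet$ A point $z\in\mathcal N_0$ is \emph{$0$-bad} if $|z|\leq r_J$ and $Z(z)>\eta$.

$\bullet$ A point $z\in\mathcal N_{j+1}$ is \emph{$(j+1)$-bad} if the ball of radius $3r_{j+1}$ around it contains two $j$-bad points at distance $\geq20r_j$ from each other.

\head{Step 2. \textit{With Positive Probability No Point Is $J$-Bad.}} Consider maps to $\R^n$ of the binary tree with its root at level $J$ and its $2^J$ leaves at level $0$. Call such a map \emph{admissible} if the root has norm $\leq5r_J$, the vertices of level $j$ lie in $\mathcal N_j$, and the two children of each vertex of level $j+1$ are within $3r_{j+1}$ of it and at least $20r_j$ apart.

The condition on children places all leaves below a vertex of level $j$ within $3(r_1+\dots+r_j)\leq4r_j$ of that vertex. This has two consequences. First, each $J$-bad point is the root of an admissible tree with $0$-bad leaves. Second, two leaves which descend from different children of a vertex of level $j+1$ are at least $12r_j$ apart. A given leaf has $2^j$ such partners, and $1+\sum_j2^je^{-12r_j}\leq2$. So the leaves of an admissible tree satisfy (\ref{sep}).

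There are at most $11^n$ positions for the root. Given its parent, each of the $2^{J-j}$ vertices of level $j<J$ has at most $(7\cdot2^jK)^n$ positions. Since $\sum_{j\geq0}2^{-j}=\sum_{j\geq0}j2^{-j}=2$, the number of admissible trees is at most
\[
11^n\prod_{j<J}(7\cdot2^jK)^{n2^{J-j}}\leq11^n(14K)^{2n2^J}.
\]
Our assumption on $N$ ensures that $c\eta^2N\geq3n\log(14K)$, with $c$ from 2.C. By that lemma, a $J$-bad point exists with probability at most
\[
11^n\big((14K)^{2n}e^{-c\eta^2N}\big)^{2^J}\leq11^n(14K)^{-n}<1.
\]
From now on we fix a realization of $G$ with no $J$-bad points.

\head{Step 3. \textit{Descent through the Scales.}} We construct smooth functions $\tau_J,\dots,\tau_0$ on $\R^m$ such that
\[
\mbox{every point of the graph of $\tau_j$ is at distance $>r_j$ from every $j$-bad point,}\leqno{(\ast_j)}
\]
\begin{equation}\label{incr}
|\tau_j-\tau_{j+1}|\leq100r_j,\qquad\|d^i(\tau_j-\tau_{j+1})\|\leq C_2\,r_j/r_{j+1}\quad(i=1,2,3).
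\end{equation}
Here $C_2$ depends only on the choice of a cutoff function of one variable. We start with $\tau_J=0$ and take $C_1\geq2C_2$. Then (\ref{incr}) gives $\|d^i\tau_j\|\leq2C_2/K\leq\eta$ for $i=1,2,3$ at every stage.

Suppose $\tau_{j+1}$ is given. Write $r=r_j$ and $\rho=r_{j+1}\geq1000r$, and let $p(x)=(x,\tau_{j+1}(x))$. The map $p$ is $\sqrt2$-Lipschitz. Each $p(x)$ is within $\rho$ of a point of $\mathcal N_{j+1}$, and this point is not $(j+1)$-bad by $(\ast_{j+1})$. Therefore
\[
\mbox{any two $j$-bad points within $2\rho$ of the same $p(x)$ are less than $20r$ apart.}\leqno{(\diamond)}
\]

Let $Y$ be the set of those $x$ for which some $j$-bad point $z(x)$ lies within $r$ of $p(x)$. If $x,x'\in Y$ and $|x-x'|\leq\rho$, then $(\diamond)$ applies to $z(x)$ and $z(x')$ and gives $|x-x'|<22r$. So if $Y_0$ is a maximal $\rho$-separated subset of $Y$, then every point of $Y$ is within $22r$ of $Y_0$.

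Let $\beta:\R^m\to[0,1]$ be a fixed smooth function of $|x|^2$, equal to $1$ for $|x|\leq\frac14$ and to $0$ for $|x|\geq\frac13$. Its first three derivatives along unit vectors are bounded independently of $m$. Put
\[
\tau_j(x)=\tau_{j+1}(x)+100r\sum_{a\in Y_0}\beta\Big(\frac{x-a}\rho\Big).
\]
The summands have disjoint supports and $\rho\geq1$, so (\ref{incr}) holds.

To check $(\ast_j)$, suppose that a $j$-bad point $z$ lies within $r$ of $y=(x,\tau_j(x))$. Then $|x-a|\leq\rho/3$ for some $a\in Y_0$. Indeed, otherwise $y=p(x)$ and $x\in Y$, so that $x$ is within $22r<\rho/3$ of $Y_0$ after all. Hence
\[
|z-p(a)|\leq r+100r+\sqrt2\rho/3\leq2\rho.
\]
By $(\diamond)$ we get $|z-z(a)|<20r$, and so $|y-p(a)|<22r$. In particular $|x-a|<22r<\rho/4$, and the bump centered at $a$ has its full height at $x$. But then the last coordinate of $y-p(a)$ is
\[
100r+\tau_{j+1}(x)-\tau_{j+1}(a)\geq100r-22r>22r,
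\]
a contradiction.

\head{Step 4. \textit{The Last Graph Is Good.}} Let $\tau=\tau_0$. By (\ref{incr}), $|\tau|\leq200r_{J-1}\leq r_J/5$. If $|x|\leq R\leq r_J/2$, then $(x,\tau(x))$ is within distance $1$ of a point $z\in\mathcal N_0$ with $|z|\leq r_J$. By $(\ast_0)$ this point is not $0$-bad. So $Z(z)\leq\eta$, which gives (\ref{good}). \QED

\head{3.B. Proof of the Almost Isometric Theorem 1.1.C.} Apply 3.A with $\eta=c\varepsilon$ for a small $c$, and let $f_R(x)=G(x,\tau(x))$. For a unit $v\in\R^m$ put $\bar v=(v,\partial_v\tau)$, so that $1\leq|\bar v|\leq1+\eta$, and let $e=(0,1)$. Then
\begin{align*}
\partial_vf_R&=dG(\bar v),\\
\partial_v^2f_R&=d^2G(\bar v,\bar v)+\partial_v^2\tau\cdot dG(e),\\
\partial_v^3f_R&=d^3G(\bar v,\bar v,\bar v)+3\partial_v^2\tau\cdot d^2G(\bar v,e)+\partial_v^3\tau\cdot dG(e).
\end{align*}
By (\ref{good}), on the ball $B^m(R)$ we have
\[
|f_R|\leq1+\eta,\quad1-\eta\leq|\partial_vf_R|\leq1+3\eta,\quad|\partial_v^2f_R|\leq\sqrt3+C\eta,\quad|\partial_v^3f_R|\leq C.
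\]
Let $R\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^2$ on compact sets. The limit satisfies the first three estimates on all of $\R^m$, and its second differential is $C$-Lipschitz.

Convolve the limit with a smooth probability density of small support. This keeps all four upper bounds, and it changes the first differential by at most $\eta$ everywhere. If $\tilde f$ is the resulting smooth map, then
\[
f(x)=\frac1{1+\eta}\,\tilde f\Big(\frac{1+\eta}{1-2\eta}\,x\Big)
\]
has the required properties. \QED

\head{3.C. Proof of $\bullet_{\geq2m}$ in 1.1.A.} For $N\geq100m^2$ we quote Gromov's equality $\D(m,N)=\sqrt{3m/(m+2)}$. So let $N<100m^2$ and $s=N/m$. Then
\[
\sqrt3-\sqrt{\frac{3m}{m+2}}\leq\frac4m\leq\frac{40}{\sqrt s},
\]
and it is enough to prove that $\D(m,N)\leq\sqrt3+C\sqrt{(\log s)/s}$.

Put $\varepsilon=C_3\sqrt{(\log s)/s}$ with a large universal $C_3$. There is a universal $s_0$ such that for $s\geq s_0$ we have $\varepsilon\leq\frac12$ and $\varepsilon^{-2}\log(1/\varepsilon)\leq s/C_3^2$. Then 1.1.C applies and gives $\D(m,N)\leq\sqrt3+\varepsilon$. For $2\leq s\leq s_0$ we use $\D(m,N)\leq\D(m,2m)\leq C$, which is deduced from 1.1.C in 4.1 below. \QED

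\section{Rolling, Truncation and Unfolding in Small Codimensions}

\subsection{Proofs of the Wide Band Theorem and of the Bound $(m/k)^\gamma$}

The rolling in [Gr2022] relies on flat normal connections, which our maps need not have. We use instead an explicit formula that requires no normal frame.

\head{4.1.A. One Step Lemma.} {\it There are universal constants $A,Q\geq2$ such that, for all integers $b\geq1$ and $1\leq a\leq\max(1,b/A)$, there is a $Q$-tame map
\[
\R^a\times B^b\to B^{a+b}.
\]}

\pf For $a=1$ take
\[
(x,y)\mapsto\tfrac14\big((2+y_1)\cos x,\ (2+y_1)\sin x,\ y_2,\dots,y_b\big).
\]
Otherwise $b\geq Aa$. If $A$ is large, 1.1.C with $\varepsilon=\frac12$ provides $f:\R^a\to B^b$ with $|v|\leq|df(v)|\leq2|v|$, $\|d^2f\|\leq3$ and $\|d^3f\|\leq C$. Define
\[
F(x,y)=\big(f(x)+y,\ (d_xf)^\ast y\big)\in\R^b\times\R^a,\qquad x\in\R^a,\ y\in B^b(1/6).
\]
Then $|F|\leq2$ and $\|dF\|,\|d^2F\|\leq C$. Write $dF(v,w)=(p,q)$, so that
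\[
p=df(v)+w,\qquad\langle q,v\rangle=\langle w,df(v)\rangle+\langle y,d^2f(v,v)\rangle.
\]
It follows that
\[
\langle p,df(v)\rangle-\langle q,v\rangle=|df(v)|^2-\langle y,d^2f(v,v)\rangle\geq\tfrac12|v|^2.
\]
Hence $|v|\leq4|p|+2|q|$, and also $|w|\leq|p|+2|v|$. So $|dF(v,w)|\geq c|(v,w)|$, and the map $\frac12F(x,y/6)$ is $Q$-tame with a universal $Q$. \QED

\head{4.1.B. Proof of 1.2.A.} Let $N=m+k$. Define $b_0=k$ and
\[
b_{j+1}=\min\big\{N,\ b_j+\max(1,\lfloor b_j/A\rfloor)\big\},
\]
and let $l$ be the first index with $b_l=N$. Every step but the last multiplies $b_j$ by at least $1+\frac1{2A}$, so that
\[
l\leq1+\frac{\log(1+m/k)}{\log(1+\frac1{2A})}.
\]
The products of the maps from 4.1.A with identity maps are $Q$-tame maps
\[
\R^{N-b_j}\times B^{b_j}\to\R^{N-b_{j+1}}\times B^{b_{j+1}}.
\]
Let $\Phi$ be their composition. The composition of the first $j$ of them changes lengths of vectors by factors between $Q^{-j}$ and $Q^j$. The norm $s_j$ of its second differential satisfies $s_{j+1}\leq Q^{2j+1}+Qs_j$, so $s_j\leq Q^{3j}$ by induction. Thus $\Phi$ is $\Lambda$-tame for $\Lambda=Q^{3l}$. This proves 1.2.A with
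\[
\gamma=9\log Q/\log(1+\tfrac1{2A})\geq1.\eqno\square
\]

\head{4.1.C. Conclusion.} The restriction of $\Phi$ to $\R^m\times\{0\}$ is a uniform immersion with $\bend\leq\Lambda^3$. By (\ref{scale}),
\begin{equation}\label{power}
\D(m,m+k)\leq C(1+m/k)^\gamma\quad\mbox{for all }m,k\geq1.
\end{equation}
This contains the first bound in $\bullet_{\leq2m}$.

\subsection{Proof of the Bound $m^{3/2}/k^{1+\alpha}$}

Gromov's torus-by-torus construction starts from the Clifford map
\[
\mathsf{Cl}:\R^k\to[-1,1]^{2k},\qquad\mathsf{Cl}(t)=(\cos t_j,\sin t_j)_{j\leq k},
\]
which is isometric and has $\bend(\mathsf{Cl})=1$. We shall fit about $k^{1+\alpha}$ dimensions, in place of $k$, into a cube of bounded side, with the same codimension and with bounded curvature.

\head{4.2.A. Truncation Lemma.} {\it If $n\geq2$, $\rho\geq1$ and $q\geq C\rho^2\log n$, then there is a $C$-tame map $\Psi:B^n(\rho)\to[-2,2]^{n+2q}$.}

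\pf Call a vector in $\R^n$ \emph{sparse} if it has at most $\rho^2$ nonzero coordinates. Sparse unit vectors $u$ satisfy $|\langle g,u\rangle|\leq\rho\max_i|g_i|$, and $\E\max_i|g_i|\leq C\sqrt{\log n}$. So (G3) yields a linear map $P:\R^n\to\R^q$ with
\[
\tfrac12|u|\leq|Pu|\leq2|u|\quad\mbox{for all sparse }u.
\]
Fix a smooth $\sigma:\R\to[-2,2]$ with $\sigma(t)=t$ on $[-1,1]$, $0\leq\sigma'\leq1$ and $|\sigma''|\leq C$. Apply it to vectors coordinatewise, and put
\[
\theta(y)=y-\sigma(y),\qquad\Psi(y)=\big(\sigma(y),\ \mathsf{Cl}(P\theta(y))\big).
\]
A point $y\in B^n(\rho)$ has at most $\rho^2$ coordinates outside $[-1,1]$. Hence $\partial_v\theta(y)$ and $\partial_v^2\theta(y)=-\partial_v^2\sigma(y)$ are sparse for \emph{every} $v$. Since $v=\partial_v\sigma+\partial_v\theta$ and $|\partial_v\Psi|^2=|\partial_v\sigma|^2+|P\partial_v\theta|^2$, we get $\frac13|v|\leq|\partial_v\Psi|\leq3|v|$. Finally,
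\[
|\partial_v^2\Psi|\leq|\partial_v^2\sigma|+|P\partial_v^2\theta|+|P\partial_v\theta|^2\leq C|v|^2.\eqno\square
\]

\head{4.2.B. Rotation Lemma.} (Compare [Gr2022, 4.1.C].) {\it If there is a uniform immersion $\R^p\to[-2,2]^{p+k}$ with $\bend\leq\kappa$, then
\[
\D(m,m+k)\leq8(\kappa+7)\frac{(m+k)^{3/2}}{p+k}\quad\mbox{for all }m\geq p.
\]}

\pf Let $f=(f_1,\dots,f_n)$ be a uniform immersion with values in $[-w,w]^n$, and let $l\leq n$ and $h\geq1$. Put $\rho_i=f_i+w+h\in[h,2w+h]$ and
\[
\hat f(x,t)=\big(\rho_1(x)e^{\ii t_1},\dots,\rho_l(x)e^{\ii t_l},\ f_{l+1}(x),\dots,f_n(x)\big),\qquad t\in\R^l.
\]
For a vector $u=(v,s)$ we have $|\partial_u\hat f|^2=|\partial_vf|^2+\sum\rho_i^2s_i^2$ and
\[
|\partial_u^2\hat f|\leq|\partial_v^2f|+\sum_{i\leq l}\big(2|s_i\,\partial_vf_i|+\rho_is_i^2\big)\leq|\partial_v^2f|+\frac2h|\partial_u\hat f|^2.
\]
Thus $\hat f$ is a uniform immersion of the same codimension into a cube of half-side $2w+h$, and $\bend(\hat f)\leq\bend(f)+2/h$.

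Perform this operation $L=\lceil\log_2\frac{m+k}{p+k}\rceil$ times, with $h=2^{j/2}$ at step $j=0,\dots,L-1$. Take $l=n$ at all steps but the last, and choose the last $l$ so as to arrive at $\R^{m+k}$. The bend grows by at most $2\sum2^{-j/2}<7$. The final half-side is at most
\[
2^L\Big(2+\sum_{j\geq0}2^{-j/2-1}\Big)\leq4\cdot2^L\leq8\,\frac{m+k}{p+k}.
\]
The circumscribed ball has radius $\sqrt{m+k}$ times the half-side, and (\ref{scale}) applies. \QED

\head{4.2.C. End of the Proof of 1.1.A.} Let $\alpha=\frac1{4\gamma}\leq\frac14$ and $k\leq m$. Lemma 4.2.B applied to $\mathsf{Cl}$ gives Gromov's bound $Cm^{3/2}/k$. So we may assume that $k$ exceeds any given universal constant.

If $m\leq k^{1+\alpha}$, then (\ref{power}) gives $\D(m,m+k)\leq Ck^{1/4}\leq Cm^{3/2}/k^{1+\alpha}$.

If $m>k^{1+\alpha}$, put
\[
p=\lfloor k^{1+\alpha}\rfloor,\qquad n=p+\lfloor k/2\rfloor,\qquad q=\lfloor k/4\rfloor,\qquad\rho=k^{1/3}.
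\]
By 4.1.C there is a uniform immersion $f:\R^p\to B^n$ with $\bend(f)\leq Ck^{1/4}\leq\rho$. The map $\rho f$ takes values in $B^n(\rho)$ and has $\bend\leq1$. As $k$ is large, $q\geq C\rho^2\log n$. By 4.2.A and (\ref{comp}),
\[
\Psi\circ(\rho f):\R^p\to[-2,2]^{n+2q}\subset[-2,2]^{p+k}
\]
is a uniform immersion with $\bend\leq C$. Now 4.2.B gives $\D(m,m+k)\leq Cm^{3/2}/k^{1+\alpha}$. \QED

\subsection{Unfolding Umbrellas and the Proof of the Whitney Theorem with Bounded Curvature}

\textbf{4.3.A. Compression Lemma.} {\it Let $X$ be a closed $m$-manifold, $p\geq\frac32m$ and $k\geq1$. Every immersion $(f_1,f_2):X\to\R^p\times\R^k$ is regularly homotopic to an immersion into $\R^p\times B^k$ with $\curv^\perp\leq C$.}

\head{Step 1. \textit{General Position.}} For maps $X^m\to\R^p$, the Thom--Boardman strata $\Sigma^2$ and $\Sigma^{1,1}$ have codimensions $2(p-m+2)$ and $2(p-m+1)$, see [Bo1967]. Both numbers exceed $m$. By Thom's transversality theorem, after a small perturbation of $f_1$ we may therefore assume the following.

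$\bullet$ The singular set $\Sigma$ of $f_1$ is a closed submanifold, and $\ell_x=\ker d_xf_1$ is a line for every $x\in\Sigma$.

$\bullet$ Let $\pi_x$ be the orthogonal projection onto $(\mathrm{im}\,d_xf_1)^\perp$, and let $0\neq e\in\ell_x$. The linear map $L_e(w)=\pi_xd^2f_1(e,w)$, which is independent of the coordinates on $X$, has kernel $T_x\Sigma$, and $L_e(e)\neq0$.

If $\Sigma$ is empty, a large multiple of $(f_1,0)$ proves the lemma. Otherwise normalize $e=e(x)$, up to sign, by $|L_e(e)|=1$. Choose a subbundle $\nu\supset\ell$ complementary to $T\Sigma$ in $TX|_\Sigma$, and give it the Euclidean norm $|\xi|=|L_e(\xi)|$. Identify a tubular neighbourhood $U$ of $\Sigma$ with $\{(x,\xi)\in\nu:|\xi|<\rho_0\}$, by a map whose differential is the identity along $\Sigma$.

We compute in finitely many relatively compact charts of $\Sigma$, over which $\nu$ has orthonormal frames with first vector $e$. Thus $e=\partial/\partial\xi_1$.

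\head{Step 2. \textit{Unfolding.}} Since $(f_1,f_2)$ is an immersion, the unit vector $u(x)=d_xf_2(e)/|d_xf_2(e)|$ is defined. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\delta<\rho_0/2$ put
\[
h(x,\xi)=\delta\,\chi(|\xi|/\delta)\,\xi_1u(x),\qquad F=(f_1,h).
\]
The product $\xi_1u$ does not depend on the sign of $e$. So $h$ is well defined, and it extends by zero to $X$.

In the rest of the proof, the constants in $O(\cdot)$ may depend on $f_1$, $f_2$ and the charts, but not on $\delta$, and they remain valid when $\rho_0$ is decreased. The constants $C$ are still universal. We have
\begin{equation}\label{hbounds}
|h|\leq2\delta^2,\qquad dh=O(\delta),\qquad d^2h=O(1),\qquad|\partial_e^2h|\leq C.
\end{equation}
The linear homotopy from $(f_1,f_2)$ to $F$ is regular. Off $\Sigma$ this is because $df_1$ is injective. On $\Sigma$ it is because both $df_2(e)$ and $dh(e)$ are positive multiples of $u$.

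\head{Step 3. \textit{First Derivatives.}} At a point $(x,\xi)\in U$ with $|\xi|=\rho$, write a tangent vector as $v=te+w$, where $w$ has no $\xi_1$-component. By Taylor's formula at $(x,0)$,
\[
df_1(v)=d_xf_1(w)+t\,d_x^2f_1(e,\xi)+O(\rho|w|+\rho^2|t|).
\]
The map $d_xf_1$ is injective on such $w$, so $|w|=O(|df_1(v)|+\rho|t|)$ if $\rho_0$ is small. Applying $\pi_x$ and using $|L_e(\xi)|=\rho$, we also get $\rho|t|\leq|df_1(v)|+O(\rho)(|w|+\rho|t|)$. For small $\rho_0$ these two estimates give
\[
\rho|t|\leq2|df_1(v)|,\qquad|w|=O(|df_1(v)|).
\]
Where $\rho\leq\delta$, we have in addition $dh(v)=\delta tu+O(\delta^2|w|)$. So for small $\delta$, everywhere in $U$,
\begin{equation}\label{first}
|t|\leq2\delta^{-1}|dF(v)|,\qquad|w|=O(|dF(v)|).
\end{equation}

\head{Step 4. \textit{Curvature.}} Write $d_x^2f_1(e,e)=L_e(e)+d_xf_1(w_0)$ with $w_0=O(1)$. By (\ref{hbounds}), at the point $(x,\xi)$,
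\[
\partial_e^2F=\big(L_e(e),\ \partial_e^2h\big)+dF(w_0)+O(\rho+\delta).
\]
For small $\rho_0$, the component of $\partial_e^2F$ normal to $F(X)$ therefore has length at most $C$. All second derivatives of $F$ are $O(1)$. Using (\ref{first}), we find in $U$
\[
\frac{|(\partial_v^2F)^\perp|}{|dF(v)|^2}\leq\frac{Ct^2+O(|t||w|+|w|^2)}{|dF(v)|^2}\leq\frac{4C}{\delta^2}+O\Big(\frac1\delta\Big).
\]
Now fix $\rho_0$. On the compact set $X\setminus U$, the immersion $F=(f_1,0)$ does not depend on $\delta$. Hence $\curv^\perp(F)\leq C/\delta^2$ for all sufficiently small $\delta$. The immersion $F/(2\delta^2)$ takes values in $\R^p\times B^k$ and has $\curv^\perp\leq C$. \QED

\head{4.3.B. Proof of 1.1.E.} Apply 4.3.A with $p=N-k$, and compose with the map $\Phi:\R^p\times B^k\to B^N$ from 1.2.A. By (\ref{comp}), the composition has $\curv^\perp\leq C(N/k)^\gamma$.

After a reflection of the target, $\Phi$ preserves orientation. The maps $z\mapsto\Phi(0)+(\Phi(sz)-\Phi(0))/s$, $0<s\leq1$, deform it through immersions to an affine map of positive determinant. So $\Phi$ is regularly homotopic to the inclusion, and composing with it does not change the regular homotopy class.

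Finally, $X$ immerses into $\R^{2m-1}$ for $m\geq2$ by [Wh1944]. Take $k=\lfloor m/2\rfloor$ for $N=2m$, and $k=\lfloor m/2\rfloor-1$ for $N=2m-1$, $m\geq4$. In both cases $N/k\leq9$. For $m=1$ use the unit circle. \QED

\section{Lower Bounds and the Remaining Gap}

\subsection{Scalar Curvature and the Proof of the Threshold Corollary}

A lower bound of order $\sqrt{m/k}$ is due to Gromov [Gr2022, 5.2 and 5.3]. For completeness we recall the argument, with a rough constant.

\head{5.1.A. Gromov's Inequality.} {\it Expanding maps $\R^m\to B^{m+k}$ and immersions $\T^m\to B^{m+k}$ satisfy}
\[
\curv^\perp\geq\sqrt{\frac{m-1}k}-1.
\]

\pf An immersion of the torus lifts to a map of $\R^m$, which becomes expanding after a homothety of the source. So let $f:\R^m\to B^{m+k}$ be expanding, with $m\geq2$ and $\curv^\perp(f)=\kappa<\infty$.

Give the ball the metric $e^{2\psi}|dy|^2$ of constant curvature $1$, where $e^\psi=2/(1+|y|^2)$. Since $e^\psi\geq1$ and $|\nabla\psi|\leq1$, the map $f$ is still expanding for this metric, and its normal curvature is at most $\kappa+1$. Each of the $k$ shape operators of an orthonormal normal frame then has norm at most $\kappa+1$. By the Gauss equation, the induced metric has
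\[
Sc\geq m(m-1)-mk(\kappa+1)^2.
\]
By the theorem of Gromov and Lawson [GL1983], a metric on $\R^m$ which dominates the Euclidean one cannot have uniformly positive scalar curvature. Hence $k(\kappa+1)^2\geq m-1$. \QED

\head{5.1.B. Proof of 1.1.B.} By 5.1.A, each of (i) and (ii) implies (iii). By (\ref{power}), (iii) implies (i).

To get (ii) from (iii), embed $\T^{m-1}$ into $\R^m=\R^m\times\{0\}\subset\R^{m+1}$ and dilate it until its curvature is below $\frac12$. Its unit normal circle bundle in $\R^{m+1}$ is an immersed $m$-torus in $\R^m\times[-1,1]\subset\R^m\times B^k$ with $\curv^\perp=1$. Composing with $\Phi$ and using (\ref{comp}), we obtain
\[
\mincurv(\T^m,B^{m+k})\leq C(1+m/k)^\gamma.\eqno\square
\]

\subsection{Open Problems}

\textbf{Exponent Problem.} For $k\leq m$, both $\D(m,m+k)$ and $\mincurv(\T^m,B^{m+k})$ now lie between two powers of the same ratio, $c(m/k)^{1/2}$ and $C(m/k)^\gamma$. The Codimension $k$ Conjecture of [Gr2022] predicts a lower bound of order $m/k$ for tori. For $k=1$ such a bound follows from the band width inequality [Gr2018]. {\it Is $m/k$ the true order for all $k\leq m$?}

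We can neither prove nor disprove this. The construction in 4.1 loses a constant factor each time the dimension of the ball doubles, and these losses add up to the exponent $\gamma$.

\head{Rate Problem.} {\it Can the logarithm be removed from $\bullet_{\geq2m}$?} It enters in step 2 of 3.A, since bumps with derivatives of size $\eta$ need a ratio of consecutive scales that grows as $\eta\to0$.

\head{Flat Tori Problem.} The maps in 1.1.C are only $(1+\varepsilon)$-isometric. {\it Are there smooth isometric immersions of $\R^m$, or of flat $m$-tori, into $B^{Cm}$ with curvatures bounded independently of $m$?}

\section{References}
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{2mm}

[Bo1967] J. M. Boardman, {\sl Singularities of differentiable maps}, Publ. Math. IH\'ES 33 (1967), 21--57.

[BW2009] R. Baraniuk, M. Wakin, {\sl Random projections of smooth manifolds}, Found. Comput. Math. 9 (2009), 51--77.

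[CL2026] O. Chodosh, C. Li, {\sl Immersions with small normal curvature}, arXiv:2602.15728.

[CT2005] E. Cand\`es, T. Tao, {\sl Decoding by linear programming}, IEEE Trans. Inform. Theory 51 (2005), 4203--4215.

[DDGHS2010] N. Dirr, P. Dondl, G. Grimmett, A. Holroyd, M. Scheutzow, {\sl Lipschitz percolation}, Electron. Commun. Probab. 15 (2010); arXiv:0911.3384.

[GL1983] M. Gromov, H. B. Lawson, {\sl Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

[Gr2018] M. Gromov, {\sl Metric inequalities with scalar curvature}, Geom. Funct. Anal. 28 (2018), 645--726.

[Gr2022] M. Gromov, {\sl Curvature, Expansion, Kolmogorov's Diameter, Hilbert's Rational Designs and Overtwisted Immersions I}, arXiv:2210.13256. Section numbers refer to the version with this title.

[Gr2025] M. Gromov, {\sl Lectures on immersions with controlled curvatures}, arXiv:2511.01796.

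[GS2017] P. Gracar, A. Stauffer, {\sl Multi-scale Lipschitz percolation of increasing events for Poisson random walks}, arXiv:1702.08748.

[LV2010] Yu. Lyubarskii, R. Vershynin, {\sl Uncertainty principles and vector quantization}, IEEE Trans. Inform. Theory 56 (2010), 3491--3501.

[Pet2024] A. Petrunin, {\sl Gromov's tori are optimal}, Geom. Funct. Anal. 34 (2024), 202--208.

[Raf2026] M. Raffaelli, {\sl Normal curvature of immersed tori of dimension at most 18}, arXiv:2608.13726.

[Rat2015] B. R\'ath, {\sl A short proof of the phase transition for the vacant set of random interlacements}, Electron. Commun. Probab. 20 (2015).

[Sz2012] A.-S. Sznitman, {\sl Decoupling inequalities and interlacement percolation on $G\times\mathbb Z$}, Invent. Math. 187 (2012), 645--706.

[Ve2018] R. Vershynin, {\sl High-Dimensional Probability}, Cambridge University Press (2018).

[Wh1944] H. Whitney, {\sl The singularities of a smooth $n$-manifold in $(2n-1)$-space}, Ann. of Math. 45 (1944), 247--293.

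[Ya2026] G. Yakovlev, {\sl The existence of non-equivariant Gromov tori}, arXiv:2608.14688.

\endgroup
\end{document}
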